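\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CH}{\widehat{\mathrm{CH}}{}}
\newcommand{\adeg}{\widehat{\deg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfn}{\mathsf{n}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\sfr}{\mathsf{r}}
\newcommand{\Vtop}{V^{\mathrm{top}}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ad}{ad}
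\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Arithmetic Hodge--Riemann relations]{Arithmetic Hodge--Riemann relations on Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G40, 14M15, 32M15, 32Q15}

\begin{abstract}
We prove the arithmetic hard Lefschetz and Hodge index conjectures of Gillet and Soul\'e for the split models of all compact Hermitian symmetric spaces, in every codimension and for every arithmetically ample hermitian line bundle. This covers all ordinary, Lagrangian and maximal orthogonal Grassmannians. The metric need not be invariant: we show that a metric of positive curvature satisfies the conjectures exactly when the height is positive. We also prove the mixed forms of both statements, for a product of different hermitian line bundles.
\end{abstract}

\maketitle

\section{Introduction}

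The Hodge index theorem of Faltings and Hriljac \cite{Fa,Hr} is a basic positivity result in the theory of arithmetic surfaces. Gillet and Soul\'e \cite{GS94} conjectured that it extends to cycles of any codimension on arithmetic varieties of any dimension. In this paper we prove their conjectures, for \emph{arbitrary} arithmetically ample metrics, on the arithmetic models of the compact Hermitian symmetric spaces.

\subsection{The arithmetic standard conjectures}

Let $X$ be a regular scheme, projective and flat over $\Z$ of relative dimension $d$, and let $\CH^*(X)$ be its arithmetic Chow ring with real coefficients. For a hermitian line bundle $\bar L$ we write $\hat L\in\CH^1(X)$ for the arithmetic first Chern class. Let $p\ge0$ be such that $m=d+1-2p\ge0$. In the form given in \cite[\S5.3]{So}, see also \cite[Conjecture~1]{KT}, the conjectures say that for every arithmetically ample $\bar L$:
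\begin{enumerate}
\item[(HL)] multiplication by $\hat L^m$ is an isomorphism $\CH^p(X)\to\CH^{d+1-p}(X)$;
\item[(HI)] if $0\ne y\in\CH^p(X)$ and $y\hat L^{m+1}=0$, then $(-1)^p\,\adeg(y^2\hat L^m)>0$.
\end{enumerate}
Arithmetic ampleness includes the conditions that the curvature of $\bar L$ is a K\"ahler form and that all horizontal cycles have positive height, cf.\ \cite[\S2.1]{Zh}.

For $p=1$, statement (HI) is a theorem of Moriwaki \cite{Mo}, and Yuan and Zhang \cite{YZ} proved a mixed version for adelic line bundles. Much less is known in higher codimension, even when $X$ has a cellular decomposition. K\"unnemann \cite{Ku} reduced the conjectures to Arakelov Chow groups and proved them for projective spaces. K\"unnemann--Maillot \cite{KM} and Takeda \cite{Ta} showed that on cellular varieties they hold after the metric is multiplied by a sufficiently small constant. As Takeda points out, it is difficult to compare this constant with the one needed for ampleness. Kresch and Tamvakis \cite{KT} settled the case of Grassmannians of lines with the standard Pl\"ucker metric, by means of estimates for Racah polynomials.

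\subsection{Symmetric flag schemes}

We consider the following class of arithmetic varieties.

\medskip
\noindent\textbf{Definition.} Let $K$ be a number field. A \emph{symmetric flag scheme} is a scheme $X=(G/P)\otimes\mathcal O_K$, where $G$ is a split simply connected semisimple group over $\Z$ and $P\ne G$ is a standard parabolic subgroup such that $P_\C$ has abelian unipotent radical.
\medskip

The manifolds $M=(G/P)(\C)$ that occur are exactly the Hermitian symmetric spaces of compact type. They are the products of Grassmannians, Lagrangian Grassmannians, maximal orthogonal Grassmannians, quadrics, the Cayley plane and the Freudenthal variety.

We put $A^p=H^{2p}(M,\R)$, and denote the class in $A^1$ of a line bundle $L$ by the same letter. We normalize $\adeg$ to be $2/[K:\Q]$ times the usual arithmetic degree. A hermitian line bundle $\bar L$ is called \emph{positively curved} if its curvature is a K\"ahler form. Its \emph{normalized height} is then
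\[ h(\bar L)=\frac{\adeg(\hat L^{d+1})}{(d+1)\int_M L^d}. \]

\subsection{Statement of the main results}

Let $X$ be a symmetric flag scheme. Our first result determines all positively curved metrics for which the conjectures hold.

\begin{mainthm}\label{A}
Let $\bar L$ be a positively curved hermitian line bundle on $X$. Then \textup{(HL)} and \textup{(HI)} hold for all $p$ if and only if $h(\bar L)>0$. In particular they hold for every arithmetically ample $\bar L$.
\end{mainthm}

Thus the scaling threshold of \cite{KM,Ta} is the point where the height changes sign. We obtain Theorem~\ref{A} as the diagonal case of a mixed statement.

\begin{mainthm}\label{B}
Let $m=d+1-2p\ge0$, and let $\bar L_0,\dots,\bar L_m$ be positively curved hermitian line bundles on $X$ with $h(\bar L_i)>0$ for all $i$. Then:
\begin{enumerate}
\item multiplication by $\hat L_1\cdots\hat L_m$ is an isomorphism $\CH^p(X)\to\CH^{d+1-p}(X)$;
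\item if $0\ne y\in\CH^p(X)$ and $y\hat L_0\cdots\hat L_m=0$, then $(-1)^p\,\adeg(y^2\hat L_1\cdots\hat L_m)>0$.
\end{enumerate}
\end{mainthm}

Behind Theorem~\ref{B} lies an inequality that needs no assumption on the heights. Let $\bar L_1,\dots,\bar L_m$ be positively curved, with curvature forms $\omega_1,\dots,\omega_m$, and put
\[ \Pi=\{\alpha\in A^p:\ \alpha L_1\cdots L_m=0\},\qquad q_i(\alpha,\alpha')=(-1)^p\int_M\alpha\alpha'\prod_{j\ne i}L_j. \]
The forms $q_i$ are positive definite on $\Pi$ by the mixed Hodge--Riemann relations. We will see that each $\alpha\in\Pi$ has a lift $\hat\alpha\in\CH^p(X)$ whose curvature is annihilated pointwise by $\omega_1\wedge\dots\wedge\omega_m$. We call such a lift \emph{adapted}. The number
\[ Q(\alpha)=(-1)^p\,\adeg(\hat\alpha^2\hat L_1\cdots\hat L_m) \]
is the same for all adapted lifts.

\begin{mainthm}\label{C}
For all $\alpha\in\Pi$ we have $Q(\alpha)\ge\sum_{i=1}^m q_i(\alpha,\alpha)\,h(\bar L_i)$.
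\end{mainthm}

Equality holds when $p=0$ and the $\bar L_i$ coincide. The proof has three steps. We show that $Q(\alpha)$ is convex along approximate geodesics in the space of K\"ahler metrics, which reduces the theorem to invariant metrics. For these we compute $Q$ by integrating over Schubert cells. What remains is a statement in representation theory.

Let $\g$ be a complex simple Lie algebra and $V$ a minuscule representation of $\g$. Let $D$ be the operator that multiplies the weight space of weight $\varpi$ by
\begin{equation}\label{defD}
D(\varpi)=\sum_{\gamma>0}\frac{\max\{(\varpi,\gamma),0\}}{\hgt\gamma}.
\end{equation}
Here $\gamma$ runs over the positive roots, $\hgt\gamma$ is its height, and $(\cdot,\cdot)$ is an invariant inner product. For $T\in\End V$ let $T^\natural=\int kTk^{-1}\,dk$ be the average over the principal $\mathrm{SU}(2)$. Let $\Vtop$ be the $\mathrm{SU}(2)$-submodule generated by a lowest weight vector.

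\begin{mainthm}\label{D}
The operator $D^\natural$ is self-adjoint, and its eigenvalue on $\Vtop$ is its smallest eigenvalue.
\end{mainthm}

For $V=\bigwedge^k\C^n$ the weights correspond to Young diagrams in a rectangle, and $D$ is the sum of the reciprocal hook lengths.

\subsection{Future directions}

Our proof does not cover a general flag scheme $G/P$. There a product of harmonic forms need not be harmonic, and the computation of Section~\ref{sec:inv} breaks down. It would be interesting to know whether Theorem~\ref{C} remains true in that setting. One may also ask for a version in which the metrics vary at the finite places.

\subsection{Overview of the paper}

Section~\ref{sec:prelim} collects facts on arithmetic Chow groups and mixed Hodge theory. Sections~\ref{sec:adapted}--\ref{sec:inv} study the form $Q$, and in Section~\ref{sec:ABC} we deduce Theorems~\ref{A}--\ref{C} from Theorem~\ref{D}. Sections~\ref{sec:avg}--\ref{sec:cheb} are independent of the earlier ones. They provide the tools for Theorem~\ref{D}, which is proved in Section~\ref{sec:D}.

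\section{Preliminaries}\label{sec:prelim}

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and usually omit wedge signs. The manifold $X(\C)$ consists of $[K:\Q]$ copies of $M$. We often use that $M$ has no odd cohomology, and that its harmonic forms for an invariant metric are exactly the invariant forms.

\subsection{Arithmetic Chow groups}

We refer to \cite{GS90,GS94} for the definitions. Each $y\in\CH^p(X)$ has a curvature $\omega(y)$, and each $(p-1,p-1)$-form $\eta$ gives a class $a(\eta)$. These forms are real and satisfy the usual sign rule under complex conjugation. We have
\[ \omega(a(\eta))=dd^c\eta,\qquad y\,a(\eta)=a(\omega(y)\eta),\qquad \adeg\,a(\eta)=\frac1{[K:\Q]}\int_{X(\C)}\eta . \]
The Bruhat decomposition and the finiteness of the class group give $\mathrm{CH}^p(X)_\R=A^p$. Hence we have a surjection $\zeta\colon\CH^p(X)\to A^p$ whose kernel is the image of $a$, and $\zeta(y)$ is the cohomology class of $\omega(y)$.

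Put $\eps=a(1)$. The product $\eps y$ depends only on $b=\zeta(y)$, and we write it as $\eps b$.

\begin{lem}\label{flat}
The map $b\mapsto\eps b$ identifies $A^{p-1}$ with the space of classes in $\CH^p(X)$ of zero curvature.
\end{lem}

\begin{proof}
The map is injective because $\adeg(y\cdot\eps b)=\int_M\zeta(y)b$. A class of zero curvature equals $a(\eta)$ with $dd^c\eta=0$, and by the $dd^c$-lemma we may take $\eta$ closed. It is therefore a sum of products $a(1_v)y_v$, where $1_v$ is the indicator function of the components over an infinite place $v$. By Dirichlet's unit theorem each $a(1_v)$ is a multiple of $\eps$.
\end{proof}

\subsection{Mixed Hodge--Riemann relations}

The pointwise part of the next theorem is due to Timorin \cite{Ti}, and the global part to Dinh and Nguy\^en \cite[Theorems A and B]{DN}.

\begin{thm}\label{HR}
Let $\omega_0,\dots,\omega_r$ be K\"ahler forms on a manifold of dimension $j+k+r$, and put $\Omega=\omega_1\cdots\omega_r$. At each point, multiplication by $\Omega$ is a bijection from $(j,k)$-forms to $(j+r,k+r)$-forms, and
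\[ i^{j-k}(-1)^{(j+k)(j+k-1)/2}f\bar f\,\Omega>0 \]
for every non-zero $(j,k)$-form $f$ with $f\omega_0\Omega=0$. On a compact manifold the same statements hold for cohomology classes.
\end{thm}

We also need a variant of \cite[Propositions 2.3 and 2.4]{DN}. The proof follows theirs.

\begin{lem}\label{exact}
Let $\Omega=\omega_1\cdots\omega_r$ be a product of K\"ahler forms on $M$, and let $j+k+r=d+1$. Let $E$ be the bundle of $(j,k)$-forms annihilated by $\Omega$. Then the exterior derivative has injective symbol on $E$. Multiplication by $\Omega$ is a bijection from exact $(j,k)$-forms to exact $(j+r,k+r)$-forms.
\end{lem}

\begin{proof}
We may assume $r\ge1$. By Theorem~\ref{HR}, multiplication by $\Omega$ is pointwise surjective on $(j,k)$-forms, and a constant multiple $\mathcal Q(f)$ of $f\bar f\omega_2\cdots\omega_r$ is positive definite on $E$. If $f\in E$ and $\xi\wedge f=0$ for a real covector $\xi\neq0$, then $\xi$ divides $f$. Thus $f\bar f=0$ and $f=0$. This proves the first claim.

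Pointwise we have $|f|^2\le C(\mathcal Q(f)+C|f\Omega|^2)$ for a large constant $C$. For exact $f$ the integral of $\mathcal Q(f)$ vanishes, so $\|f\|_{L^2}\le C\|f\Omega\|_{L^2}$. This gives injectivity.

Now let $dd^c\phi$ be an exact $(j+r,k+r)$-form. By the same estimate in bidegree $(k,j)$, the functional $dd^cv\,\Omega\mapsto\int\phi\,dd^cv$, for $v$ of bidegree $(k-1,j-1)$, is well defined and bounded in the $L^2$-norm. So there is an $L^2$-form $u$ such that the current $f=dd^cu$ satisfies $f\Omega=dd^c\phi$. After subtracting a smooth form, $f$ becomes a distributional section of $E$ with smooth exterior derivative. By the first claim and elliptic regularity, $f$ is smooth.
\end{proof}

\section{Adapted lifts}\label{sec:adapted}

Let $\bar L_0,\dots,\bar L_m$ be positively curved, where $m=d+1-2p$. We abbreviate
\[ \Lambda=L_1\cdots L_m,\qquad \hat\Lambda=\hat L_1\cdots\hat L_m,\qquad \Omega=\omega_1\cdots\omega_m. \]
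By Lemma~\ref{exact}, each $\alpha\in\Pi$ has a unique closed representative of bidegree $(p,p)$ on $X(\C)$ that is annihilated by $\Omega$. By uniqueness it is real and obeys the sign rule. Hence adapted lifts exist. Two of them differ by a class $\eps b$, so $Q$ is a well-defined quadratic form on $\Pi$.

The next proposition is a mixed counterpart of the reductions in \cite{Ku} and \cite[\S1]{KT}.

\begin{prop}\label{reduction}
Suppose that $Q$ is positive definite. If $p\ge1$, suppose the same for the form $Q'$ in codimension $p-1$ attached to $\bar L_0,\bar L_0,\bar L_1,\dots,\bar L_m$. Then statements \textup{(1)} and \textup{(2)} of Theorem~\ref{B} hold.
\end{prop}

\begin{proof}
For $p=0$ both spaces in (1) are one-dimensional and the claim is clear. Let $p\ge1$. Call $y\in\CH^p(X)$ primitive if $y\hat L_0\hat\Lambda=0$, and put $\langle y,y'\rangle=(-1)^p\adeg(yy'\hat\Lambda)$. Primitive classes are orthogonal to all multiples of $\hat L_0$.

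We first prove (2). Let $y$ be primitive. The map $L_0\Lambda\colon A^{p-1}\to A^{d+1-p}$ is bijective. We can therefore write $\zeta(y)=\alpha+L_0\beta$ with $\alpha\in\Pi$, and then $L_0^2\Lambda\beta=0$. Choose adapted lifts $\hat\alpha$ and $\hat\beta$, with the zero class lifted by zero. By Lemma~\ref{flat} and the same bijectivity, there are unique $b_1,b_2\in A^{p-1}$ for which
\[ y_1=\hat\alpha-\eps b_1,\qquad y_2=\hat L_0\hat\beta-\eps b_2 \]
are primitive. The remainder $y_3=y-y_1-y_2$ is primitive and has the form $a(\eta)$.

The class $y_1$ is adapted, so it is orthogonal to the image of $a$. Also $\eps y_3=0$. It follows that $y_1,y_2,y_3$ are pairwise orthogonal. We have $\langle y_1,y_1\rangle=Q(\alpha)$. As $\hat\beta\hat L_0^2\hat\Lambda=\eps b_2L_0\Lambda$, we have
\[ \langle y_2,y_2\rangle=-\langle y_2,\eps b_2\rangle=(-1)^{p-1}\int_M\beta b_2L_0\Lambda=Q'(\beta). \]

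To treat $y_3$, put $\theta=\bar\partial\eta$. The form $\theta\omega_0\Omega$ is closed and of odd degree, hence exact. By Lemma~\ref{exact} there is an exact $(p-1,p)$-form $\theta'$ with $(\theta-\theta')\omega_0\Omega=0$. Since $\theta'$ is $dd^c$-exact, Stokes' theorem and Theorem~\ref{HR} give
\[ (-1)^p\int\eta\,dd^c\eta\,\Omega=\frac{(-1)^p}{2\pi}\int i\theta\bar\theta\,\Omega=\frac{(-1)^p}{2\pi}\int i(\theta-\theta')(\bar\theta-\bar\theta')\,\Omega\ge0 . \]
If equality holds then $\theta=\theta'$, so $dd^c\eta=0$ and $y_3=\eps b$. Primitivity gives $bL_0\Lambda=0$, whence $y_3=0$. This proves (2), and with it the injectivity in (1).

For surjectivity, note that $\Lambda\colon A^p\to A^{d+1-p}$ is onto. By Lemmas~\ref{flat} and~\ref{exact} it then suffices to show that the image contains $\eps A^{d-p}$. It contains $\eps\Lambda A^{p-1}$, and $\Lambda A^{p-1}$ is the annihilator of $\Pi$ under Poincar\'e duality. For $\alpha\in\Pi$ we have $\hat\alpha\hat\Lambda=\eps c_\alpha$ with $\int_M\alpha c_\alpha=(-1)^pQ(\alpha)$. Since $Q$ is definite, the $c_\alpha$ span $A^{d-p}/\Lambda A^{p-1}$.
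\end{proof}

\section{Variation of the metrics}\label{sec:var}

Let $U\subset G(\C)$ be the standard compact form. For a dominant character $\lambda$ of $P$, let $v_\lambda$ generate the highest weight line of the Weyl module over $\Z$. Give this module the $U$-invariant norm with $\|v_\lambda\|=1$. We let $\bar L_\lambda$ be the pullback of $\overline{\mathcal O}(1)$ along $gP\mapsto[gv_\lambda]$, and call it a \emph{standard} hermitian line bundle.

Let $\bar L_1,\dots,\bar L_m$ be positively curved, with $m\geq1$. Let $\bar L_i^\circ$ be the standard bundle with the same class in $A^1$ as $L_i$, and let $Q^\circ$ be the corresponding form on $\Pi$. Our argument is modelled on Chen's use of approximate geodesics to minimize energy functionals \cite{Ch}.

\begin{prop}\label{convex}
For all $\alpha\in\Pi$ we have
\[ Q(\alpha)-Q^\circ(\alpha)\ge\sum_{i=1}^mq_i(\alpha,\alpha)\bigl(h(\bar L_i)-h(\bar L_i^\circ)\bigr). \]
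\end{prop}

\begin{proof}
Write $\hat L_i=\hat L_i^\circ+a(\varphi_i)$, and let $\omega_{i,0}$ be the curvature of $\bar L_i^\circ$. Both sides will be averages over the components of $X(\C)$, so we work on one copy of $M$.

Let $\tau$ be the coordinate on the strip $\Sigma=\{0\le\operatorname{Re}\tau\le1\}$. Put $t=\operatorname{Re}\tau$ and $\kappa=i\,d\tau\,d\bar\tau$, and fix $\delta>0$. By \cite{Ch} there is a smooth path $\varphi_{i,t}$ from $0$ to $\varphi_i$ such that $\tilde\omega_i=\omega_{i,0}+dd^c\varphi_{i,t}$ is a K\"ahler form on $M\times\Sigma$ with
\begin{equation}\label{geod}
\tilde\omega_i^{d+1}=\delta\,\omega_{i,0}^d\,\kappa .
\end{equation}
Let $\omega_{i,t}$ be its restriction to a fibre, and put $\tilde\Omega=\prod_i\tilde\omega_i$ and $\Omega_t=\prod_i\omega_{i,t}$.

Let $\alpha_t$ be the representative of $\alpha$ with $\alpha_t\Omega_t=0$. The closed $(p,p)$-forms annihilated by $\Omega_t$ are the kernel of an elliptic operator $d^*d$ on the bundle $E$ of Lemma~\ref{exact}, and this kernel has constant dimension $\dim\Pi$. So $\alpha_t$ is smooth in $t$. The form $\alpha_0$ is the invariant representative. Using the Green operator of $\omega_{1,0}$ we write $\alpha_t=\alpha_0+dd^c\eta_t$ with $\eta_t$ smooth in $t$ and $\eta_0=0$. Set
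\begin{align*}
F(t)&=(-1)^p\int_M\Bigl(\eta_t(\alpha_0+\alpha_t)\Omega_t+\alpha_0^2\sum_i\varphi_{i,t}\prod_{j<i}\omega_{j,0}\prod_{j>i}\omega_{j,t}\Bigr),\\
\mathcal E_i(t)&=\frac1{(d+1)\int_ML_i^d}\int_M\varphi_{i,t}\sum_{j=0}^d\omega_{i,0}^j\,\omega_{i,t}^{d-j}.
\end{align*}
Then $Q(\alpha)-Q^\circ(\alpha)$ is the average of $F(1)$ over the components, and $h(\bar L_i)-h(\bar L_i^\circ)$ is that of $\mathcal E_i(1)$. Since invariant forms of top degree are proportional,
\begin{equation}\label{deriv}
F'(0)=(-1)^p\sum_i\int_M\dot\varphi_{i,0}\,\alpha_0^2\prod_{j\ne i}\omega_{j,0}=\sum_iq_i(\alpha,\alpha)\,\mathcal E_i'(0).
\end{equation}

The operator $dd^c$ commutes with integration over $M$. By \eqref{geod}, $\mathcal E_i''$ is therefore a fixed multiple of $\delta$, so $\mathcal E_i(1)=\mathcal E_i'(0)+O(\delta)$. In the same way,
\[ dd^cF=(-1)^p\int_M\tilde\alpha^2\tilde\Omega,\qquad\text{where }\tilde\alpha=\alpha_0+dd^c\eta_t\text{ on }M\times\Sigma . \]
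We claim that this is non-negative. Granting the claim, $F$ is convex and $F(1)\ge F'(0)$. The proposition then follows from \eqref{deriv} on letting $\delta\to0$.

The claim is clear for $p=0$, so let $p\ge1$. As $\tilde\alpha\tilde\Omega$ vanishes on every fibre, we can write
\[ \tilde\alpha\tilde\Omega=d\tau\,\Theta+d\bar\tau\,\bar\Theta+\kappa\,\Psi \]
with forms $\Theta,\Psi$ on $M$ that depend on $\tau$. The left side is closed, so $\Theta$ is closed on $M$. It has odd degree and is thus exact. Fix $\tau$. By Lemma~\ref{exact} there is an exact $(p-1,p)$-form $\theta$ with $(\Theta+\theta\Omega_t)\omega_{1,t}=0$. By Theorem~\ref{HR} there is then a real $(p-1,p-1)$-form $\gamma$ such that $\beta=d\tau\,\theta+d\bar\tau\,\bar\theta+\kappa\gamma$ satisfies
\[ (\tilde\alpha+\beta)\,\tilde\Omega\,(\omega_{1,t}+\kappa)=0 \]
at all points of $M\times\{\tau\}$. Theorem~\ref{HR} in dimension $d+1=2p+m$ gives $(-1)^p(\tilde\alpha+\beta)^2\tilde\Omega\ge0$ at these points. Finally, $(\tilde\alpha+\beta)^2\tilde\Omega-\tilde\alpha^2\tilde\Omega$ is $\kappa$ times a linear combination of the exact forms $\theta\bar\Theta$, $\bar\theta\Theta$ and $\theta\bar\theta\Omega_t$. Its integral over $M$ vanishes, which proves the claim.
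\end{proof}

\section{Standard metrics and Schubert cells}\label{sec:inv}

Arithmetic intersections for standard metrics have been computed by Maillot \cite{Ma}, Tamvakis \cite{Tam} and Kaiser--K\"ohler \cite{KK}, among others. We need a basis in which the arithmetic correction to the Chevalley formula is diagonal. The integrals that arise are closely related to Lu's formulas for Kostant's harmonic forms \cite{Lu}.

Let $w$ run over the minimal coset representatives for $P$ in the Weyl group. Let $X_w\subset X$ be the Schubert scheme, of relative dimension $\ell(w)$, and let $\sigma_w\in A^{\ell(w)}$ be the dual basis. Put $I_w=\{\beta>0:w\beta<0\}$, and let $N_w$ be the product of the root groups of the $-\beta$ with $\beta\in I_w$. The open cell of $X_w$ is $\dot wN_wP/P$, with $\dot w\in G(\Z)\cap U$.

Let $s_w$ be the section of $L_\lambda$ given by the coefficient of $\dot wv_\lambda$. It generates $L_\lambda$ on the cell over $\Z$. Its divisor on $X_w$ is therefore a combination of Schubert schemes.

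\begin{lem}\label{GK}
Let $\eta$ be an invariant form of bidegree $(\ell(w),\ell(w))$ on $M$. Integrating over the complex Schubert variety, we have
\[ -\int_{X_w}\log\|s_w\|^2\,\eta=D_\lambda(w)\int_{X_w}\eta,\qquad D_\lambda(w)=\sum_{\beta\in I_w}\frac{\langle\lambda,\beta^\vee\rangle}{\hgt(-w\beta^\vee)} . \]
\end{lem}

\begin{proof}
For $n\in N_w(\C)$ write $n=ub$ according to the Iwasawa decomposition, with $u\in U$ and $b$ in the Borel subgroup. Let $|n|_\nu>0$ be the value of the real weight $\nu$ on the torus part of $b$. Then $\|s_w\|(\dot wnP)=|n|_{-\lambda}$.

The image of $\operatorname{Lie}N_w$ in $\operatorname{Lie}G/\operatorname{Lie}P$ is stable under the Borel subgroup. Indeed, let $\beta\in I_w$ and $\gamma>0$, and suppose that $\beta-\gamma$ is a root of the unipotent radical. As the radical is abelian, $\gamma$ is a root of the Levi factor. So $w\gamma>0$ and $\beta-\gamma\in I_w$.

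The derivative of $n\mapsto\dot wnP$ is the action of $b$ on this subspace, followed by translation by $\dot wu\in U$. The sum of the roots in $I_w$ is $\rho-w^{-1}\rho$, where $\rho$ is half the sum of the positive roots. Hence $\eta$ pulls back to a constant multiple of $|n|^{-2}_{\rho-w^{-1}\rho}\,dn$.

The Gindikin--Karpelevich formula \cite[Ch.~IV, \S6]{He} for a complex group says that
\[ \int_{N_w(\C)}|n|_{\nu+\rho}^{-2}\,dn=c_w\prod_{\beta\in I_w}\langle\nu,\beta^\vee\rangle^{-1} \]
whenever all factors are positive, with $c_w$ independent of $\nu$. Take $\nu=z\lambda-w^{-1}\rho$ and form the logarithmic derivative at $z=0$.
\end{proof}

Write $M=\prod_jM_j$ with $M_j$ irreducible, so that $A^*=\bigotimes_jH^*(M_j,\R)$. Let $\ell_j$ be the ample generator coming from $M_j$, and $\hat\ell_j$ its standard lift. Let $D_j$ be the operator $\sigma_w\mapsto D_\lambda(w)\sigma_w$ for the corresponding fundamental weight $\lambda$. It acts on the $j$-th tensor factor only.

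The parabolic subgroup of $M_j$ is defined by a minuscule coweight $\mu$. The Chevalley formula identifies $H^*(M_j)$ with the minuscule representation of lowest weight $-\mu$ of the dual Lie algebra, in such a way that $\sigma_w$ has weight $-w\mu$ and $\ell_j$ acts as a principal nilpotent element; see \cite{Gr}. Scale the inner product so that $\langle\lambda,\cdot\rangle=(\mu,\cdot)$. The coroots $-w\beta^\vee$ with $\beta\in I_w$ are exactly the positive coroots that pair positively with $-w\mu$. Thus $D_j$ is the operator \eqref{defD}.

\begin{prop}\label{splitting}
There is a linear section $\alpha\mapsto\hat\alpha$ of $\zeta$, whose values have invariant curvature, such that $\hat\ell_j\hat\alpha=\widehat{\ell_j\alpha}+\eps D_j^\natural\alpha$ for all $j$ and $\alpha$.
\end{prop}

\begin{proof}
We use the height pairing $\adeg(y\,|\,Z)$ of \cite[\S2.3]{BGS}. We have $\adeg(\eps b\,|\,X_v)=\int_{X_v}b$. So $\sigma_w$ has a unique lift $\tilde\sigma_w$ with invariant curvature and with $\adeg(\tilde\sigma_w\,|\,X_v)=0$ whenever $\ell(v)=\ell(w)-1$. Extend this lift linearly.

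For $\ell(v)=\ell(w)$, the induction formula for heights and Lemma~\ref{GK} give
\[ \adeg(\hat\ell_j\tilde\sigma_w\,|\,X_v)=\adeg(\tilde\sigma_w\,|\operatorname{div}s_v)-\int_{X_v}\log\|s_v\|^2\,\omega(\tilde\sigma_w)=D_\lambda(w)\,\delta_{vw}. \]
By Lemma~\ref{flat} this means that $\hat\ell_j\tilde\alpha=\widetilde{\ell_j\alpha}+\eps D_j\alpha$.

The operator $D_j^\natural-D_j$ on $H^*(M_j,\R)$ has weight zero for $\mathfrak{sl}_2$ and no invariant component. It therefore equals $[\ell_j,Z_j]$ for an operator $Z_j$ of degree $-1$ on that factor. The section $\hat\alpha=\tilde\alpha+\eps\sum_jZ_j\alpha$ has the required property.
\end{proof}

\section{Proof of Theorems~\ref{A}, \ref{B} and~\ref{C}}\label{sec:ABC}

In this section we assume Theorem~\ref{D}.

\begin{proof}[Proof of Theorem~\ref{C}]
If $m=0$ then $\Pi=0$, so let $m\ge1$. By Proposition~\ref{convex} we may assume that all $\bar L_i$ are standard. Write $\hat L_i=\sum_ja_{ij}\hat\ell_j$ with $a_{ij}>0$, and put $N_i=\sum_ja_{ij}D_j^\natural$. These operators commute with all $\ell_j$, so they preserve $\Pi$. The lifts of Proposition~\ref{splitting} are adapted, and for $\alpha,\alpha'\in\Pi$ we find
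\begin{equation}\label{Qinv}
(-1)^p\,\adeg(\hat\alpha'\hat\alpha\,\hat L_1\cdots\hat L_m)=\sum_iq_i(\alpha',N_i\alpha).
\end{equation}

The left side is symmetric in $\alpha$ and $\alpha'$. Applying this to a single factor $M_j$ and using the Lefschetz decomposition, we see that $D_j^\natural$ is self-adjoint for the Poincar\'e pairing. Hence $N_i$ is self-adjoint for the positive definite form $q_i$ on $\Pi$.

Next apply \eqref{Qinv} with $p=0$ and all bundles equal to $\bar L_i$. This shows that $h(\bar L_i)$ is the eigenvalue of $N_i$ on $1\in A^0$. By Theorem~\ref{D} it is the smallest eigenvalue of $N_i$. So $q_i(\alpha,N_i\alpha)\ge h(\bar L_i)\,q_i(\alpha,\alpha)$, and the theorem follows from \eqref{Qinv}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
When all heights are positive, Theorem~\ref{C} shows that the forms $Q$ and $Q'$ of Proposition~\ref{reduction} are positive definite. This gives Theorem~\ref{B}, and the sufficiency in Theorem~\ref{A}. Conversely, (HI) for $p=0$ says that $h(\bar L)>0$.
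\end{proof}

\section{Averages over the principal $\mathrm{SU}(2)$}\label{sec:avg}

From now on $V$ is a minuscule representation of a simple Lie algebra $\g$, with highest weight $\mu$, and $\rho$ is half the sum of the positive roots of $\g$. We choose an orthonormal weight basis of $V$ in which the Chevalley generators have entries $0$ and $1$. The principal $\mathfrak{sl}_2$ is spanned by $x=\rho^\vee$, a positive combination $e$ of the raising generators, and $f=e^*$, with
\[ [x,e]=e,\qquad[x,f]=-f,\qquad[e,f]=2x. \]

We regard a real function $u$ on the weights as a diagonal operator. Then $u^\natural$ is self-adjoint. It acts by a scalar on $\Vtop$, which has multiplicity one.

By \cite{Ko}, $\g$ is an orthogonal sum of irreducible $\mathrm{SU}(2)$-modules $\g_i$ of dimension $2m_i+1$, where the $m_i\ge1$ are the exponents. In particular $Y^\natural=0$ for $Y\in\g$, so that \emph{affine functions of the weight have scalar average}. Let $T_i\in\g_i$ be a self-adjoint unit vector of weight zero. The $T_i$ form an orthonormal basis of the Cartan subalgebra. Put $C_i=(T_i^2)^\natural\ge0$, and let $H_m=1+\frac12+\dots+\frac1m$.

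\begin{lem}\label{sumrules}
We have
\[ D^\natural=\sum_iH_{m_i}C_i,\qquad \sum_iC_i=(\mu,\mu),\qquad\sum_im_iC_i=(\mu,\rho). \]
\end{lem}

\begin{proof}
Schur orthogonality gives $(YY^*)^\natural=C_i$ for every unit vector $Y\in\g_i$. Let $E_\gamma$ be a unit root vector. Since $V$ is minuscule, $E_\gamma E_\gamma^*$ is the function $\max\{(\varpi,\gamma),0\}$. The sum of $YY^*$ over an orthonormal basis of a subspace of $\g$ does not depend on the basis. Hence
\begin{equation}\label{heightj}
\sum_{\hgt\gamma=j}(E_\gamma E_\gamma^*)^\natural=\sum_{m_i\ge j}C_i\qquad(j\ge1).
\end{equation}
Dividing by $j$ and summing gives the first formula. The second holds because all weights have the same length. The third follows from the second, as $\sum_i(2m_i+1)C_i$ is the Casimir operator $(\mu,\mu+2\rho)$.
\end{proof}

\begin{example}
For the Grassmannian of lines in $\mathbb P^3$ we have $V=\bigwedge^2\C^4$, with components of dimension $5$ and $1$. On these $(C_1,C_2,C_3)$ equals $(\frac25,\frac15,\frac25)$ and $(0,1,0)$. The eigenvalues of $D^\natural$ are $\frac{43}{30}$ and $\frac32$.
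\end{example}

\section{Supermodular functions}\label{sec:super}

The weights of $V$ form a distributive lattice for the usual partial order \cite{Pr}. A real function $v$ on this lattice is \emph{supermodular} if
\[ v(\varpi\vee\varpi')+v(\varpi\wedge\varpi')\ge v(\varpi)+v(\varpi') \]
for all $\varpi,\varpi'$. It is enough to check this when $\varpi$ and $\varpi'$ both cover their meet.

Let $\psi_0$ be the lowest basis vector, and put $\psi_j=e^j\psi_0/j!$ and $\psi=\sum_j\psi_j$. The $\psi_j$ span $\Vtop$, and all coordinates $\psi_\varpi$ of $\psi$ are positive. For $Y$ in the split real form of $\g$ we define a function
\[ u_Y(\varpi)=(Y\psi)_\varpi/\psi_\varpi . \]
We also put $\sfa=\ad(e-x)$ and $\sfb=\ad(f+x)$. The next proposition is our source of operator inequalities.

\begin{prop}\label{PF}
Suppose that $u_Y$ is supermodular, and let $Z=(1-\sfb)\sfa Y$. Then $u_Z^\natural$ is positive semidefinite and vanishes on $\Vtop$.
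\end{prop}

\begin{proof}
Put $v=u_Y$ and $R=[[e,v],f]=evf+fve-vef-fev$. As $R$ is a commutator with $f$, we have $R^\natural=0$. Since $[e,f]$ is diagonal, $ef$ and $fe$ have the same entry $c\ge0$ at a pair $\varpi\ne\varpi'$. The only possible intermediate weights are the meet and the join. Therefore $R$ is symmetric, with
\[ R_{\varpi\varpi'}=c\,\bigl(v(\varpi\wedge\varpi')+v(\varpi\vee\varpi')-v(\varpi)-v(\varpi')\bigr)\ge0 . \]

Let $x\psi_0=-J\psi_0$, and put $A=e-x$ and $B=f+x$. The $\mathfrak{sl}_2$-relations give $A\psi=B\psi=J\psi$ and $R=[[A,v],B]+[A,v]$. As $v\psi=Y\psi$, we get $[A,v]\psi=(\sfa Y)\psi$, and then $R\psi=Z\psi=u_Z\psi$. The usual ground state identity now reads
\[ \langle(u_Z-R)\xi,\xi\rangle=\frac12\sum_{\varpi\ne\varpi'}R_{\varpi\varpi'}\,\psi_\varpi\psi_{\varpi'}\Bigl|\frac{\xi_\varpi}{\psi_\varpi}-\frac{\xi_{\varpi'}}{\psi_{\varpi'}}\Bigr|^2\ge0 . \]
The operator $u_Z-R$ commutes with $x$ and kills $\psi$, so it kills each $\psi_j$. Its average is $u_Z^\natural$, and the proposition follows.
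\end{proof}

\section{Exterior powers and divided differences}\label{sec:ext}

Let $n=2s+1\ge2$ be an integer and $I=\{-s,-s+1,\dots,s\}$. Let $W$ be the space of real functions on $I$, and $W_k$ the subspace of polynomials of degree less than $k$. We realize the principal $\mathfrak{sl}_2$ of $\mathfrak{sl}(W)$ by multiplication with the coordinate $x$ and by
\[ (eF)(x)=(s+x)F(x-1),\qquad(fF)(x)=(s-x)F(x+1). \]
The operators $e$ and $f$ are adjoint for the weights $\binom{2s}{s+x}$. We write $F[S]$ for the divided difference of $F$ at the points of $S\subset I$, and put $P_S=\prod_{a\in S}(x-a)$.

The weights of $\bigwedge^kW$ are the $k$-subsets $S\subset I$. Meets and joins are given by the pointwise minima and maxima of the counting functions $a\mapsto|S\cap[a,s]|$. The vector $\psi$ spans $\bigwedge^kW_k$. Therefore
\[ u_Y(S)=\tr(\pi_SY), \]
where $\pi_S\colon W\to W_{|S|}$ is Lagrange interpolation at $S$. We use this formula for all $Y\in\End W$ and all $S$. Let $\partial$ denote differentiation on $W=W_n$. For $g\in W$, evaluating the trace in the Lagrange basis gives
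\begin{equation}\label{ug}
u_{g\partial}(S)=\sum_{a,b\in S,\ a<b}g[a,b].
\end{equation}

Let $\F_j$ be the space of operators that map $W_k$ into $W_{k+j}$ for all $k$. If $Y\in\F_0$, then $u_Y(S)$ depends only on $|S|$. Let $\mathcal C\subset W$ be the closed convex cone generated by the functions $1/(z-x)$ with $z\in\R$ and $|z|>s$.

\begin{prop}\label{poisson}
For each $g\in\mathcal C$ there is $Y\in\End W$ such that $(1-\sfb)\sfa Y\equiv-g\partial$ modulo $\F_0$, and such that $u_Y$ is supermodular on $k$-subsets for every $k$.
\end{prop}

We need two lemmas. Let $R\subset I$ have $k-2$ elements, and suppose that $R'=R\cup\{a,a+1,b,b+1\}$ is a subset of $I$ with $k+2$ elements.

\begin{lem}\label{second}
For all $Y\in\End W$ we have
\[ \sum_{i,j\in\{0,1\}}(-1)^{i+j}\,u_Y(R\cup\{a+i,b+j\})=\bigl([Y,x]P_R\bigr)[R']. \]
\end{lem}

\begin{proof}
Let $S$ avoid $a$ and $a+1$. By Newton's formula, $\pi_{S\cup\{a+1\}}-\pi_{S\cup\{a\}}$ is the rank one operator $F\mapsto F[S\cup\{a,a+1\}]\,P_S$. So
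\[ u_Y(S\cup\{a+1\})-u_Y(S\cup\{a\})=(YP_S)[S\cup\{a,a+1\}]. \]
Apply this to $S=R\cup\{b+1\}$ and $S=R\cup\{b\}$, and use $F[T]=((x-c)F)[T\cup\{c\}]$. The result follows because $(x-b)Y(x-b-1)-(x-b-1)Y(x-b)=[Y,x]$.
\end{proof}

Put $A_0=e-x-s$ and $B_0=f+x-s$, so that
\[ A_0F=(s+x)\bigl(F(x-1)-F(x)\bigr),\qquad B_0F=(s-x)\bigl(F(x+1)-F(x)\bigr). \]
Both operators lie in $\F_0$ and act on $W_{i+1}/W_i$ by $-i$.

\begin{lem}\label{flow}
Let $\Theta$ be a product of operators $\exp(tA_0)$ and $\exp(tB_0)$ with $t\ge0$. Then $(\Theta g\Theta^{-1}P_R)[R']\ge0$ for all $g\in\mathcal C$.
\end{lem}

\begin{proof}
We may take $g=1/(z-x)$. The reflection $x\mapsto-x$ exchanges $A_0$ and $B_0$ and replaces $z$ by $-z$. It introduces the signs $-1$, $(-1)^{k-2}$ and $(-1)^{k+1}$ in $g$, $P_R$ and the divided difference, and these cancel. So we may assume $z>s$.

The polynomial $F=\Theta^{-1}P_R$ has degree $k-2$, and $gF-F(z)g$ is a polynomial of smaller degree. Hence
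\[ (\Theta gF)[R']=F(z)\cdot(\Theta g)[R']. \]
We show that both factors are non-negative.

Put $p_i=(x-s)(x-s+1)\cdots(x-s+i-1)$. We have
\[ (x-r)p_i=p_{i+1}+(s-i-r)p_i,\qquad -A_0p_i=ip_i+i(n-i)p_{i-1},\qquad-B_0p_i=ip_i. \]
Multiplying the factors of $P_R$ in decreasing order of the roots, we see that $P_R$ is a non-negative combination of the $p_i$. The same is then true of $F$. As $p_i(z)>0$, we get $F(z)\ge0$.

For $\phi\in W$ let $\phi_j$ be its $j$-th forward difference, a function on $\{-s,\dots,s-j\}$. By induction on $j$,
\begin{align*}
(A_0\phi)_j(x)&=(s+x)\bigl(\phi_j(x-1)-\phi_j(x)\bigr)-j\phi_j(x),\\
(B_0\phi)_j(x)&=(s-j-x)\bigl(\phi_j(x+1)-\phi_j(x)\bigr)-j\phi_j(x).
\end{align*}
The off-diagonal coefficients are non-negative, so $\Theta$ preserves the condition $\phi_j\ge0$. This condition holds for $\phi=g$. A divided difference of order $j$ at points of $I$ is a non-negative combination of $j$-th forward differences. Thus $(\Theta g)[R']\ge0$.
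\end{proof}

\begin{proof}[Proof of Proposition~\ref{poisson}]
Both $\sfa$ and $\sfb$ act on $\F_j/\F_{j-1}$ by $-j$. So $(1-\sfb)\sfa$ is invertible on $\End W/\F_0$, and the congruence has a solution $Y$.

Put $\sfn=\ad x$. The relations $[\sfn,\sfa]=\sfa+\sfn$ and $[\sfn,\sfb]=\sfn-\sfb$ give
\[ \sfn(1-\sfb)\sfa=-\sfb(\sfa+1)\sfn . \]
We have $\sfn\F_0\subset\F_1$. The operator $[g\partial,x]-g$ kills $W_{n-1}$ and so lies in $\F_0$. Applying $\sfn$ to the congruence, we obtain $\sfb(\sfa+1)[Y,x]\equiv g$ modulo $\F_1$. The eigenvalues of $\sfb$ and $\sfa+1$ on $\End W/\F_1$ are negative. In this quotient we therefore have
\[ [Y,x]=\int_0^\infty\!\!\int_0^\infty\exp(t)\,\exp(t\sfa)\exp(t'\sfb)g\;dt\,dt'. \]
The functional $T\mapsto(TP_R)[R']$ vanishes on $\F_1$. By Lemma~\ref{flow} it is non-negative on the integrand. Lemma~\ref{second} now shows that $u_Y$ is supermodular.
\end{proof}

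\section{Discrete Chebyshev polynomials}\label{sec:cheb}

Our next task is to find $g\in\mathcal C$ for which the average of \eqref{ug} reproduces the harmonic numbers of Lemma~\ref{sumrules}. Let $t_0,\dots,t_{n-1}$ be the orthonormal polynomials for the counting measure on $I$, with leading coefficients $k_m>0$. Put $b_j=k_{j-1}/k_j$, and define polynomials
\begin{equation}\label{defg}
g_j=b_j\,t_{j-1}t_j\quad(1\le j\le n-1),\qquad g=\sum_{j=1}^{n-1}\frac{g_j}j .
\end{equation}

\begin{lem}\label{coeff}
For $0\le m\le n-1$ we have $\sum_{a,b\in I}g[a,b]\,t_m(a)t_m(b)=H_{n-1}-H_m$, where $g[a,a]=g'(a)$.
\end{lem}

\begin{proof}
We show that the corresponding sum for $g_j$ is $1$ if $m<j$ and $0$ otherwise. We have
\[ g_j[a,b]=b_j\,t_j[a,b]\,t_{j-1}(b)+b_j\,t_j(a)\,t_{j-1}[a,b]. \]
The polynomial $t_m(a)\sum_bt_{j-1}[a,b]t_m(b)$ has degree at most $j-2$, so the second term contributes nothing. The polynomial $t_m(b)\sum_at_j[a,b]t_m(a)$ vanishes if $m\ge j$. If $m<j$ it has degree $j-1$ and leading coefficient $k_j$, so the first term contributes $b_jk_j/k_{j-1}=1$.
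\end{proof}

\begin{prop}\label{pick}
The restriction of $g$ to $I$ lies in $\mathcal C$.
\end{prop}

The proof rests on the following lemma.

\begin{lem}\label{resolvent}
For $\lambda>1/4$ put
\[ \Gamma_\lambda=\sum_{m=0}^{n-1}\frac{t_m^2}{m(m+1)+\lambda}\in W. \]
Then $x\Gamma_\lambda\in\mathcal C$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{pick}]
The three-term recurrence gives $xt_m^2=g_m+g_{m+1}$ on $I$, with $g_0=g_n=0$. The numbers
\[ \beta_m=\int_0^1\frac{y^m\,dy}{1+y}=\int_0^\infty\frac{\exp(-(m+\frac12)\tau)}{2\cosh(\tau/2)}\,d\tau \]
satisfy $\beta_{j-1}+\beta_j=1/j$. Hence $g=x\sum_m\beta_mt_m^2$ on $I$. Parseval's formula for the sine transform gives
\[ \beta_m=\frac2\pi\int_0^\infty\frac{\xi\,\phi(\xi)\,d\xi}{m(m+1)+\frac14+\xi^2},\qquad\phi(\xi)=\int_0^\infty\frac{\sin\xi\tau}{2\cosh(\tau/2)}\,d\tau . \]
Here $\phi>0$, because $1/\cosh$ is decreasing. So $g$ is an integral of the functions $x\Gamma_\lambda$, $\lambda>1/4$, against a positive measure.
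\end{proof}

\begin{proof}[Proof of Lemma~\ref{resolvent}]
Put $c(y)=n^2/4-y^2$ and $c_\pm=c(x\pm\frac12)$. Consider the difference operator
\[ (\mathcal JF)(x)=c_+\bigl(F(x)-F(x+1)\bigr)+c_-\bigl(F(x)-F(x-1)\bigr). \]
As $c(\pm n/2)=0$, it acts on $W$. There it is symmetric for the counting measure, and comparing leading terms gives $\mathcal Jt_m=m(m+1)t_m$. Thus $\Gamma_\lambda$ is the diagonal of $(\mathcal J+\lambda)^{-1}$. We will write it as the Cauchy transform of a squared solution outside $I$.

\emph{Step 1: a solution outside $I$.} Let $\chi$ be the solution of $(\mathcal J+\lambda)\chi=0$ on $\{s+1,s+2,\dots\}$ with $\chi(s+1)=1$. The vector
\[ v(z)=\bigl(\chi(z),\ z^{-1}c(z-\tfrac12)(\chi(z)-\chi(z-1))\bigr) \]
satisfies $v(z+1)=(1+N/z+O(z^{-2}))v(z)$ with $N=\left(\begin{smallmatrix}0&-1\\\lambda&-1\end{smallmatrix}\right)$. Since $\lambda>1/4$, the eigenvalues of $N$ are distinct with real part $-1/2$. Hence $v(z)=O(z^{-1/2})$.

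Define
\[ \sfp(z)=\chi(z)^2\quad(z\ge s+1),\qquad \sfr(y)=c(y)\bigl(\chi(y+\tfrac12)-\chi(y-\tfrac12)\bigr)^2\quad(y\ge s+\tfrac32). \]
Extend them to odd functions on $s+\Z$ and $s+\frac12+\Z$ that vanish at the remaining points. Both decay like the inverse of the argument. Write $\sfp_\pm=\sfp(x\pm1)$ and $\sfr_\pm=\sfr(x\pm\frac12)$. Multiplying the equation for $\chi$ by $2\chi(x)$, and by $c_+(\chi(x+1)-\chi(x))+c_-(\chi(x)-\chi(x-1))$, we find on all of $s+\Z$ that
\begin{equation}\label{square}
\begin{gathered}
(\mathcal J+2\lambda)\sfp+\sfr_++\sfr_-=0,\\
(2c_++\lambda)\sfr_+-(2c_-+\lambda)\sfr_--\lambda c_+(\sfp_+-\sfp)-\lambda c_-(\sfp-\sfp_-)=0 .
\end{gathered}
\end{equation}

\emph{Step 2: Cauchy transforms.} The series
\[ \check\sfp(x)=\sum_z\frac{\sfp(z)}{z-x}=\sum_{z>s}\frac{2z\,\sfp(z)}{z^2-x^2},\qquad\check\sfr(x)=\sum_y\frac{\sfr(y)}{y-x} \]
define even meromorphic functions. We claim that they satisfy \eqref{square} identically.

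Substitute them into the two left sides. By \eqref{square} all residues cancel, so we obtain entire functions. These are $O(|x|^2)$ on the circles with radius in $\frac14+\Z$, and hence are polynomials. In a sector around the imaginary axis, $\check\sfp$ and $\check\sfr$ are $O(|x|^{-1})$. By Cauchy's estimates their $j$-th derivatives are $O(|x|^{-1-j})$ in a smaller sector. So along the imaginary axis the first polynomial tends to zero and the second is bounded. The second is also odd. Both therefore vanish.

\emph{Step 3: restriction to $I$.} Put $2\check\sfq(y)=c(y)\bigl(\check\sfp(y+\frac12)+\check\sfp(y-\frac12)\bigr)-\check\sfr(y)$, and write $\check\sfq_\pm=\check\sfq(x\pm\frac12)$ and $b=c_++c_-+\lambda$. Then \eqref{square} becomes
\begin{equation}\label{symsq}
\check\sfq_++\check\sfq_-=b\,\check\sfp,\qquad c_\pm^2\,\check\sfp_\pm=c_\mp^2\,\check\sfp_\mp-2b\,\check\sfq_\mp+b^2\,\check\sfp .
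\end{equation}
Let $\mathcal S\subset W$ be the two-dimensional space of $F$ with $(\mathcal J+\lambda)F=0$ at the interior points of $I$. For $F\in\mathcal S$, the pair $\bigl(F^2,\ c(y)F(y-\frac12)F(y+\frac12)\bigr)$ satisfies \eqref{symsq} at the interior points. Such a solution is determined by its three values at $-s$, $-s+\frac12$ and $-s+1$. So the restriction of $(\check\sfp,\check\sfq)$ comes from a tensor $T\in\operatorname{Sym}^2\mathcal S$.

At $x=\pm s$ the function $c_\pm^2\check\sfp_\pm$ vanishes. By \eqref{symsq}, $T$ is annihilated by the squares of the two linear forms $l_\pm(F)=((\mathcal J+\lambda)F)(\pm s)$. These forms are independent, because $\mathcal J+\lambda$ is invertible on $W$. Hence $T$ is a multiple of $F_+F_-$, where $F_\pm$ spans $\ker l_\pm$. By the usual formula for the inverse of a tridiagonal matrix, $\Gamma_\lambda$ is also a multiple of $F_+F_-$.

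Both $\check\sfp$ and $\Gamma_\lambda$ are positive on $I$. So $x\Gamma_\lambda$ is a positive multiple of
\[ x\,\check\sfp(x)=\sum_{z>s}z\,\chi(z)^2\Bigl(\frac1{z-x}+\frac1{-z-x}\Bigr), \]
which lies in $\mathcal C$.
\end{proof}

\section{Proof of Theorem~\ref{D}}\label{sec:D}

We go through the list of minuscule representations, for which we refer to \cite{Gr}. We write $T\sim T'$ if $T-T'$ is a scalar. In the first two subsections $g$ is the polynomial \eqref{defg}, and $Y$ is the operator given by Propositions~\ref{poisson} and~\ref{pick}. We may take $Y$ to have trace zero.

For $S\subset I$ put $\tau_m(S)=\sum_{a\in S}t_m(a)$. Expanding $g[a,b]$ on $I\times I$ in the basis $t_m(a)t_{m'}(b)$, we get from \eqref{ug} and Lemma~\ref{coeff} that
\begin{equation}\label{expand}
2u_{g\partial}(S)=\sum_{m,m'}\gamma_{mm'}\,\tau_m(S)\tau_{m'}(S)-\sum_{a\in S}g'(a),\qquad\gamma_{mm}=H_{n-1}-H_m .
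\end{equation}
Multiplication by $t_m$ spans the zero weight space in the component of $\End W$ of dimension $2m+1$. Indeed, $x^j$ lies in the sum of the components of dimension at most $2j+1$, and the components are orthogonal for the trace form.

\subsection{Exterior powers}

Let $V=\bigwedge^kW$, with the trace form on $\g$. Then $\tau_0$ is constant, and $\tau_m=T_m$ for $m\ge1$. We have $(T_mT_{m'})^\natural=0$ for $m\ne m'$, and the last term of \eqref{expand} is affine. By Lemma~\ref{sumrules},
\[ -2u_{g\partial}^\natural\sim\sum_m(H_m-H_{n-1})C_m\sim D^\natural . \]
For $Z=(1-\sfb)\sfa Y$ we have $u_Z\sim-u_{g\partial}$. Thus $D^\natural\sim2u_Z^\natural$, and Proposition~\ref{PF} gives the theorem in this case.

\subsection{Spin representations}

Let $s$ be an integer. The symmetric form
\[ (F,F')\mapsto\sum_{x\in I}(-1)^x\binom{2s}{s+x}F(x)F'(-x) \]
on $W$ is invariant under $e$, $x$ and $f$, and it satisfies $W_k^\perp=W_{n-k}$. Let $\dagger$ denote the adjoint for this form. Let $\g=\mathfrak{so}(W)$, which has the same principal $\mathfrak{sl}_2$ as $\mathfrak{sl}(W)$, and let $V$ be its spin representation.

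The Cartan subalgebra consists of the odd functions $t$ on $I$. The weights of $V$ are $t\mapsto\frac12\sum_{a\in S}t(a)$, for the sets $S$ with $S\sqcup(-S)=I\setminus\{0\}$. These sets are characterized by
\[ |S\cap[1-a,s]|=|S\cap[a,s]|+a-1\qquad(1\le a\le s+1). \]
It follows that $S\mapsto S$ and $S\mapsto S\cup\{0\}$ embed the weights of $V$ as sublattices in the lattices of $s$-subsets and of $(s+1)$-subsets.

Write $u^V$ for the functions of Section~\ref{sec:super} attached to $V$. The representation $\bigwedge^sW$ is the Cartan square of $V$. Along the orbit of the lowest weight vector, its coordinate at $S$ is therefore a constant times the square of the coordinate in $V$. Differentiating gives $2u^V_T(S)=\tr(\pi_ST)$ for $T\in\g$. A comparison of kernels and images shows that $\pi_S^\dagger=1-\pi_{S\cup\{0\}}$. Hence for all $T\in\End W$,
\begin{equation}\label{fold}
2u^V_{T-T^\dagger}(S)=u_T(S)+u_T(S\cup\{0\})-\tr T .
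\end{equation}

In particular $u^V_{Y-Y^\dagger}$ is supermodular. Put $Z=(1-\sfb)\sfa(Y-Y^\dagger)$. The map $T\mapsto T-T^\dagger$ commutes with $\sfa$ and $\sfb$. So by \eqref{fold} and \eqref{ug}, the function $u^V_Z(S)$ differs from $-u_{g\partial}(S)$ by an affine function of the weight.

On the weights of $V$, the function $\tau_m$ is constant for even $m$. The odd $m$ are the exponents of $\g$, and for these $\tau_m=cT_m$ with $c\neq0$ independent of $m$. As before, \eqref{expand} gives $2(u_Z^V)^\natural\sim c^2D^\natural$, and Proposition~\ref{PF} applies.

A half-spin representation of $\mathfrak{so}_{2s+2}$ restricts to the spin representation of $\mathfrak{so}_{2s+1}$, with the same principal $\mathrm{SU}(2)$ and the same weight lines. In standard coordinates the roots $\epsilon_i\pm\epsilon_j$ with $1\le j<i\le s$ have height $i\pm j$ in both algebras. The other positive roots contribute to \eqref{defD} a linear combination of the functions $\max\{\varpi_i,0\}$. These are affine, since $\varpi_i=\pm\frac12$. So the theorem holds for half-spin representations as well.

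\subsection{The remaining cases}

In the remaining cases $V$ is multiplicity free under $\mathrm{SU}(2)$. For the standard representation of $\mathfrak{sp}_{2r}$ we have $V=\Vtop$, and there is nothing to prove. The other algebras are simply laced, and we give their roots square length $2$.

Consider a component of $V$ of dimension $2J+1$. Let $w_m$ be the eigenvalue on it of $\sum_{m_i=m}C_i/(\mu,\mu)$. By Lemma~\ref{sumrules}, the $w_m$ form a probability distribution on the exponents with mean $(\mu,\rho)/(\mu,\mu)$. We must show that $\sum_mw_mH_m$ is smallest on $\Vtop$. Since $T_1$ is proportional to $x$,
\[ w_1=\frac{J(J+1)}{3(\rho,\rho)(\mu,\mu)} . \]
Let $l_{a,b}$ be the affine function that agrees with the concave sequence $H_m$ at $m=a$ and $m=b$.

\emph{The standard representation of $\mathfrak{so}_{2r}$.} Here $V$ is the sum of $\Vtop$ and an invariant line, and the mean is $r-1$. The line is killed by $\mathfrak{so}_{2r-1}$, whose complement in $\g$ is a single $\g_i$ with $m_i=r-1$. So on this line the distribution is concentrated at its mean. The claim follows from Jensen's inequality.

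\emph{Type $E_6$.} The exponents are $1,4,5,7,8,11$, and $J\in\{8,4,0\}$. We have $(\mu,\mu)=4/3$, $(\mu,\rho)=8$ and $(\rho,\rho)=78$. So the mean is $6$ and $w_1=J(J+1)/312$. On $\Vtop$ we get
\[ \sum_mw_mH_m\le l_{7,8}(6)-\tfrac{72}{312}\bigl(l_{7,8}(1)-1\bigr)<2.28, \]
while on the other two components
\[ \sum_mw_mH_m\ge l_{4,11}(6)-\tfrac{20}{312}\bigl(l_{4,11}(1)-1\bigr)>2.30 . \]

\emph{Type $E_7$.} The exponents are $1,5,7,9,11,13,17$, and $2J\in\{27,17,9\}$. We have $(\mu,\mu)=3/2$, $(\mu,\rho)=27/2$ and $(\rho,\rho)=399/2$. So the mean is $9$ and $w_1=4J(J+1)/3591$.

Let $\theta$ be the highest root. Each of the five highest weights of $V$ is the only weight of its height, so its weight vector lies in $\Vtop$. These weights satisfy $(\varpi,\theta)=1$. Taking the trace of \eqref{heightj} with $j=17$ over $\Vtop$, we find $w_{17}\ge\frac23\cdot\frac5{28}=\frac5{42}$ there. On $\Vtop$ we therefore get
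\[ \sum_mw_mH_m\le l_{9,11}(9)-\tfrac{783}{3591}\bigl(l_{9,11}(1)-1\bigr)-\tfrac5{42}\bigl(l_{9,11}(17)-H_{17}\bigr)<2.579, \]
while on the other two components
\[ \sum_mw_mH_m\ge l_{5,17}(9)-\tfrac{323}{3591}\bigl(l_{5,17}(1)-1\bigr)>2.587 . \]
This completes the proof of Theorem~\ref{D}, and hence of Theorems~\ref{A}, \ref{B} and~\ref{C}. \qed

\end{document}
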